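\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Weierstrass polynomials and symplectic isotopy]
{Weierstrass polynomials\\ and the symplectic isotopy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A short proof is given that the symplectic surfaces of a fixed degree $d$ in
$\cp^2$ form one symplectic isotopy class. It covers Shevchishin's theorem,
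which is the case $d\le 6$, and works equally for every $d$. The deformation
problem is reduced to a fixed point equation on the initial curve. The
Leray--Schauder theorem then splits off a line, and induction on $d$ finishes
the argument. No local isotopy theorem is used.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The following question is known as the symplectic isotopy problem.

\smallskip
\emph{Suppose that two closed connected symplectic surfaces in a symplectic
$4$-manifold are homologous. Can one of them be moved to the other through
embedded symplectic surfaces?}
\smallskip

Fintushel and Stern \cite{Fi-St} found manifolds in which this fails. For
$\cp^2$ with the Fubini--Study form $\omega$, a positive answer was obtained by
Gromov \cite{Gro} in degrees $d\le2$, by Sikorav \cite{Sk-1} for $d=3$, by
Shevchishin \cite[Theorem~1]{Sh} for $d\le6$, and by Siebert and Tian
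\cite{Si-Ti} for $d\le17$. A recent preprint of Li, Li and Sun \cite{L-L-S}
treats all degrees, and nodal curves as well. Its authors attribute the smooth
case in all degrees to a preprint of Gu, which has a different proof.

The purpose of this paper is a simpler proof of Shevchishin's theorem. The
bound on the degree plays no role in it. Throughout, symplectic surfaces are
smooth, embedded, and oriented by $\omega$.

\begin{mainthm}\label{thm1}
For every $d\ge1$, the closed connected symplectic surfaces of degree $d$ in
$\cp^2$ form a single symplectic isotopy class.
\end{mainthm}

The proofs in \cite{Sh}, \cite{Si-Ti} and \cite{L-L-S} follow a
pseudoholomorphic curve along a path of almost complex structures. The curve can
degenerate, and a local isotopy theorem for arbitrary reduced singularities is
needed to carry its isotopy class past the degeneration. We avoid this step. We
also need no moduli spaces of curves of positive genus, no generic almost
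complex structures, no analysis of cusps, and no gluing. Beyond textbook
material, the proof uses two quoted results: the Leray--Schauder continuation
theorem and Gromov's theorem on pseudoholomorphic lines. They are stated as
Propositions \ref{LS} and \ref{gromov}.

\subsection{Overview of the proof}
A pencil of lines turns a symplectic surface into the zero set of a polynomial
\[
P(z,w)=w^d+a_1(z)w^{d-1}+\dots+a_d(z)
\]
with smooth coefficients. One can arrange that $P$ is holomorphic near the zeros
of its discriminant and near $z=\infty$, where it is asymptotic to
\[
T_d(z,w):=(w-z)(w-2z)\cdots(w-d\cdot z).
\]
We call such polynomials \emph{admissible}. Their zero sets may be singular, but
adding a small generic constant makes a whole path of them nonsingular. In this
way Section~3 deduces Theorem~\ref{thm1} from

\begin{mainthm}\label{thm2}
Every admissible polynomial of degree $d$ is joined to $T_d$ by an admissible
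homotopy.
\end{mainthm}

The main idea is to keep the initial curve $C=\{P_0=0\}$ as a fixed reference.
The roots of $P_0$ solve an equation $\partial w/\partial\bar z=b(z,w)$. If the
roots of another polynomial $P$ solve the same equation, then the restriction
$R=P|_C$ satisfies
\[
\dbar R=\alpha R,
\]
where the form $\alpha$ depends on $P$ but is \emph{bounded independently of
$P$}. Moreover, $P$ is recovered from $R$ by Lagrange interpolation. So all
linear analysis takes place on one Riemann surface, with estimates that hold
however large or singular the curve $\{P=0\}$ becomes. This analysis is done in
Section~1.

In Section~2 degree theory gives a connected set of admissible polynomials along
which one asymptote of the curve is translated arbitrarily far. After rescaling,
the polynomial is close to $(w-d\cdot z+1)T_{d-1}$. A linear factor can then be
split off, and induction applies to the other factor.

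\smallskip
Several ingredients are borrowed. The Cauchy--Riemann equation for Weierstrass
polynomials, and the device of making it integrable near singular points, come
from Siebert and Tian \cite{Si-Ti}. The vanishing argument in Lemma \ref{linear}
is the automatic transversality of \cite{Gro} and \cite{H-L-S}. Restricting a
family of curves to one of its members is the classical idea of the
characteristic series. The rescaling towards concurrent lines was suggested by
\cite{L-L-S}. The passage between symplectic and braided surfaces is known
\cite{Au-Ka,Kh-Ku,Si-Ti} and is proved here for completeness. We know Gu's
preprint only through its citation in \cite[\S1.1]{L-L-S}, so we cannot compare
our argument with it.

\section{Admissible polynomials and their curves}

\subsection{Admissible polynomials}
Let $V_d$ be the space of complex polynomials in $w$ of degree less than $d$,
and let $\calp_d:=w^d+V_d$. We write $|p|$ for the largest modulus of a
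coefficient of $p$. The discriminant of $p=\prod_j(w-\zeta_j)\in\calp_d$ is
$\Delta(p):=\prod_{j\ne k}(\zeta_j-\zeta_k)$. A map $P:\cc\to\calp_d$ is also
regarded as a function $P(z,w)$, and $\dbar P:=\partial P/\partial\bar z$.

\begin{defi}\label{adm}
A smooth map $P:\cc\to\calp_d$ is an \emph{admissible polynomial} of degree $d$
if
\begin{itemize}
\item[(i)] the support of $\dbar P$ is compact and contains no zero of
$\Delta(P)$;
\item[(ii)] $z^{-d}P(z,zw)\to T_d(1,w)$ in $\calp_d$ as $z\to\infty$.
\end{itemize}
It is \emph{nonsingular} if $P$, $\partial_zP$ and $\partial_wP$ have no common
zero. An \emph{admissible homotopy} is a smooth map $(t,z)\mapsto P_t(z)$ which
satisfies (i) on $[0,1]\times\cc$ and (ii) for each $t$. We denote the resulting
equivalence relation by $\sim$.
\end{defi}

In an admissible homotopy, $z^{-d}P_t(z,zw)$ is holomorphic on a fixed disc
around $z=\infty$. By Cauchy's formula it is smooth there jointly in $t$ and
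$1/z$.

Two kinds of homotopies will be used repeatedly. First, $P\sim s^{-d}P(sz,sw)$
for all $s>0$. Second, for admissible $P$ and $P'$,
\begin{equation}\label{segment}
P\sim P'\quad\text{if}\quad
\Delta\bigl((1-t)P+tP'\bigr)\ne0\ \text{ on }\ \supp\dbar P\cup\supp\dbar P'
\ \text{ for all } t\in[0,1].
\end{equation}

\begin{lem}\label{sard}
Let $P_t$ be an admissible homotopy. For almost every sufficiently small
$a\in\cc$, the family $P_t+a$ is an admissible homotopy of nonsingular
polynomials.
\end{lem}

\begin{proof}
By compactness, (i) persists for small $a$, and (ii) is unaffected. Suppose that
$(z,w)$ is a singular point of $P_t+a$. Then $w$ is a multiple root, so
$\dbar P_t(z)=0$ by (i). Hence the map $(t,z,w)\mapsto P_t(z,w)$ has real rank
at most $1$ at this point, and $-a$ is a critical value. Now apply Sard's
theorem.
\end{proof}

\subsection{The curve of a nonsingular polynomial}\label{curve}
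Let $P_0$ be admissible and nonsingular, and let $C=C(P_0)$ be the closure of
$\{P_0=0\}$ in $\cp^2$. Where $\partial_wP_0\ne0$, it is locally a graph over
the $z$-axis. Near its other finite points it is a nonsingular complex curve, by
(i). Over a neighbourhood of $z=\infty$ it consists of $d$ disjoint holomorphic
discs, on which $w/z$ tends to $1,\dots,d$. Thus $C$ is a closed embedded
surface. We give it the complex structure for which $z:C\to\cp^1$ is
holomorphic. The function $w$ is smooth on the finite part of $C$, but in
general not holomorphic.

Let $H=\infty_1+\dots+\infty_d$ be the divisor of poles of $z$, and let
$N:=\mathcal O_C((d-1)H)$. We regard a section of $N$ as a function $R$ on
$C\setminus H$, represented near $H$ by $z^{1-d}R$. The values of $z^{1-d}R$ at
the points $\infty_j$ form a vector $R|_H\in\cc^d$. We use the Sobolev space
$W^{1,4}(C,N)$, with norm $\|R\|$. It embeds compactly in $C^0(C,N)$.

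Fix a nonempty compact set $K\subset\cc$ which contains $\supp\dbar P_0$ and no
zero of $\Delta(P_0)$. In Sections 1 and 2, the letter $c$ denotes positive
constants that depend only on $P_0$ and on auxiliary choices fixed with it.

\begin{lem}\label{interp}
Let $R\in W^{1,4}(C,N)$ be holomorphic outside $z^{-1}(K)$. There is a unique
continuous map $I(R)=\sum_{k=1}^dq_k(z)w^{d-k}:\cc\to V_d$ whose restriction to
$C\setminus H$ is $R$. It is linear in $R$, of class $W^{1,4}_{\rm loc}$,
holomorphic outside $K$, and
\begin{equation}\label{growth}
|q_k(z)|\le c\,\|R\|\,(1+|z|)^{k-1}.
\end{equation}
As $z\to\infty$, the polynomial $z^{1-d}I(R)(z,zw)$ tends to the element of
$V_d$ whose values at $1,\dots,d$ are given by $R|_H$.
\end{lem}

\begin{proof}
Where the roots $w_i(z)$ of $P_0$ are distinct, we must put
\[
I(R)(z,w):=\sum_{i=1}^d\frac{R(z,w_i)}{\partial_wP_0(z,w_i)}\cdot
\frac{P_0(z,w)}{w-w_i}.
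\]
This has the stated regularity there, and is bounded by $c\|R\|$ on $K$. Near a
point of $C$ over $z_0$ with ramification index $m$, the function
$|\partial_wP_0|$ is comparable to $|z-z_0|^{1-1/m}$. Hence
$I(R)=o(|z-z_0|^{-1})$, and the singularity at $z_0$ is removable.

The polynomial $z^{1-d}I(R)(z,zw)=\sum_k z^{1-k}q_k(z)w^{d-k}$ takes the values
$z^{1-d}R$ at the points $w_i/z$, which tend to $1,\dots,d$. This gives the last
assertion, and \eqref{growth} outside a fixed large disc. The maximum principle
gives \eqref{growth} on the complement of $K$ in that disc.
\end{proof}

\subsection{The linear Cauchy--Riemann equation}
For a $(0,1)$-form $\alpha$ of class $L^4$ on $C$ consider the operator
\[
D_\alpha:W^{1,4}(C,N)\to L^4(C,\Lambda^{0,1}\otimes N)\oplus\cc^d,\qquad
D_\alpha R:=(\dbar R-\alpha R,\ R|_H).
\]

\begin{lem}\label{linear}
The operators $D_\alpha$ have right inverses $G_\alpha$ which depend
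continuously on $\alpha\in L^4$ in the operator norm, and which are uniformly
bounded on bounded sets of forms $\alpha$.
\end{lem}

\begin{proof}
The $(1,0)$-form $dz/\partial_wP_0$ is smooth and nowhere zero on $C\setminus
H$, since near a ramification point it equals $-dw/\partial_zP_0$. Near each
$\infty_j$ it is meromorphic of order $d-3$. Each component of $C$ contains some
number $d'\ge1$ of points of $H$, and so its genus $g$ satisfies
\begin{equation}\label{degree}
2g-2=d'(d-3)<d'(d-2).
\end{equation}
The right hand side is the degree of $N(-H)$ on that component.

Let $\eta$ be an antiholomorphic $1$-form. Then $\dbar-\eta$ defines a
holomorphic line bundle $N_\eta$ with the same degrees as $N$. By \eqref{degree}
and Serre duality, $H^1(N_\eta(-H))=0$. Therefore $H^1(N_\eta)=0$ and the
evaluation $H^0(N_\eta)\to\cc^d$ is onto. So $D_\eta$ is onto, with
finite-dimensional kernel. Continuous families of right inverses exist locally
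in $\eta$, and a partition of unity combines them into a global family $G_\eta$.
It is bounded on bounded sets, because the forms $\eta$ constitute a
finite-dimensional space.

In general, the Hodge decomposition gives $\alpha=\dbar u+\eta$, where
$u\in W^{1,4}(C,\cc)$ and $\eta$ are bounded linear functions of $\alpha$. Since
$W^{1,4}(C,\cc)$ is a Banach algebra, the operators
\[
G_\alpha(\phi,v):=e^u\,G_\eta\bigl(e^{-u}\phi,\ e^{-u}|_H\cdot v\bigr)
\]
have the required properties.
\end{proof}

\section{Deformation of admissible polynomials}

We keep $P_0$, $C$ and $K$ as above, assume $d\ge2$, and put $n:=d(d-1)$.

\subsection{The equation for polynomials}
Choose a smooth function $\theta$ on $\cc$ which equals $1$ near $0$ and is
supported in a disc around $0$ of radius smaller than the least distance between
two roots of $P_0(z)$, $z\in K$. Put
\[
b(z,w):=\sum_{i=1}^d\theta\bigl(w-w_i(z)\bigr)\,
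\frac{\partial w_i}{\partial\bar z}(z)
\]
where the roots $w_i(z)$ of $P_0$ are distinct, and $b:=0$ elsewhere. This is a
smooth function with compact support in $K\times\cc$. For $z\in K$ it is
constant in $w$ on a disc of fixed radius around each $w_i(z)$, with value
$\partial w_i/\partial\bar z$. Let $M$ be its Lipschitz constant in $w$.

For $p=\prod_j(w-\zeta_j)\in\calp_d$ define
\[
F(z,p):=-\sum_{j=1}^d b(z,\zeta_j)\prod_{k\ne j}(w-\zeta_k)\ \in V_d.
\]
This is the velocity of $p$ when each root $\zeta_j$ moves with velocity
$b(z,\zeta_j)$. The map $F$ is continuous, and smooth where $\Delta(p)\ne0$. It
satisfies
\begin{equation}\label{Fbounds}
|F(z,p)|\le c\,|p|,\qquad
\bigl|d\Delta_p\bigl(F(z,p)\bigr)\bigr|\le nM\,|\Delta(p)|.
\end{equation}
The first bound holds because only roots in a fixed disc contribute to $F$, and
for these $|p/(w-\zeta_j)|\le c|p|$. The second holds because each of the $n$
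factors $\zeta_j-\zeta_k$ of $\Delta$ moves with speed at most
$M|\zeta_j-\zeta_k|$.

For $(z,w)\in C$ with $z\in K$ set
\[
A(z,w,p):=\sum_{j=1}^d\frac{b(z,w)-b(z,\zeta_j)}{w-\zeta_j},
\]
where a term with $\zeta_j=w$ is read as $0$. Each term vanishes for $\zeta_j$
near $w$, so $A$ is continuous. Clearly
\begin{equation}\label{Abound}
|A(z,w,p)|\le M d\qquad\text{for all }p\in\calp_d.
\end{equation}
The definitions give $F(z,p)(w)+b(z,w)\,p'(w)=A(z,w,p)\,p(w)$. Now let
$P:\cc\to\calp_d$ be any map of class $W^{1,4}_{\rm loc}$, and let $R:=P|_C$. On
a sheet $w=w_i(z)$ the chain rule reads $\partial R/\partial\bar z=\dbar
P+b\,\partial_wP$. We obtain the basic identity
\begin{equation}\label{key}
\frac{\partial R}{\partial\bar z}-A(z,w,P)\,R
=\bigl(\dbar P-F(z,P)\bigr)\big|_C\qquad\text{over }K.
\end{equation}

\subsection{The fixed point problem}
To keep the solutions admissible we switch $F$ off near the discriminant. Fix a
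smooth function $\chi:\rr\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. For $0<\eps<1$ put $\chi_\eps(p):=\chi(|\Delta(p)|/\eps)$. We are
going to solve $\dbar P=(1-\chi_\eps(P))F(z,P)$.

Let $X:=C^0(K,V_d)$. For $Q\in X$ put $P:=P_0+Q$ on $K$, and define $(0,1)$-forms
on $C$ by
\[
\alpha(Q):=A(z,w,P)\,d\bar z,\qquad
\phi(Q):=-\chi_\eps(P)\,F(z,P)(w)\,d\bar z
\]
over $K$, and by zero elsewhere. Let $v\in\cc^d$ be the vector of values of
$T_{d-1}(1,w)$ at $w=1,\dots,d$. For $\lambda\ge0$ set
\[
\Psi(\lambda,Q):=I\Bigl(G_{\alpha(Q)}\bigl(\phi(Q),\lambda v\bigr)\Bigr)\Big|_K
\ \in X.
\]
The maps $\alpha$ and $\phi$ are continuous from $X$ to $L^4$ and bounded on
bounded sets. By Lemma \ref{linear}, the interpolation formula, and the
compactness of $W^{1,4}\subset C^0$, the map $\Psi$ is continuous and takes
bounded sets to relatively compact sets. The constants $c$ below do not depend on
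$\eps$, $\lambda$ or $\tau$.

\begin{lem}\label{apriori}
Suppose that $Q=\tau\Psi(\lambda,Q)$ with $\tau\in[0,1]$. Put
$R:=\tau G_{\alpha(Q)}(\phi(Q),\lambda v)$, and extend $P$ to $\cc$ by
$P:=P_0+I(R)$. Then $P$ satisfies condition {\rm(ii)} of Definition \ref{adm},
and
\begin{equation}\label{pde}
\dbar P=\bigl(1-\tau\chi_\eps(P)\bigr)F(z,P).
\end{equation}
If $\eps$ is small enough, independently of $\lambda$, $\tau$ and $Q$, then
\begin{equation}\label{Rbound}
\|Q\|_X+\|R\|\le c\,\bigl(\lambda+\eps^{1/(2n)}\bigr).
\end{equation}
\end{lem}

\begin{proof}
Condition (ii) follows from \eqref{growth}. We have $P|_C=R$ and
$\dbar R-\alpha(Q)R=\tau\phi(Q)$. So by \eqref{key}, for almost every $z\in K$
the two sides of \eqref{pde} agree at the $d$ roots of $P_0(z)$. Both lie in
$V_d$, hence they are equal. Outside $K$ both sides vanish.

Put $\delta(z):=\Delta(P(z))$. By \eqref{pde} and \eqref{Fbounds},
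$\dbar\delta=\mu\delta$ with $|\mu|\le nM$ and $\mu=0$ outside $K$. The Cauchy
transform $u:=\mu*\frac1{\pi z}$ satisfies $\dbar u=\mu$, $|u|\le c$ and
$u(\infty)=0$. The function $e^{-u}\delta$ is entire. By (ii) it is asymptotic
to $\kappa z^n$, where $\kappa:=\Delta(T_d(1,\cdot))\ne0$. Thus
\[
\delta(z)=\kappa\,e^{u(z)}\,(z-z_1)\cdots(z-z_n)
\]
for some points $z_j$. It follows that the set $\{|\delta|\le2\eps\}$ is covered
by $n$ discs of radius $c\,\eps^{1/n}$. The form $\phi(Q)$ vanishes except over
this set, so \eqref{Fbounds} and \eqref{growth} give
$\|\phi(Q)\|_{L^4}\le c\,\eps^{1/(2n)}(1+\|R\|)$. By \eqref{Abound} and Lemma
\ref{linear}, $\|G_{\alpha(Q)}\|\le c$. Therefore
\[
\|R\|\le c\lambda+c\,\eps^{1/(2n)}(1+\|R\|).
\]
For small $\eps$ the term containing $\|R\|$ on the right can be absorbed.
Finally, $\|Q\|_X\le c\|R\|$ by \eqref{growth}.
\end{proof}

We use the continuation theorem of Leray and Schauder \cite{Le-Sch}, see also
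\cite{Maw}, in the following form. The parameter $\tau$ serves to show that
$\mathrm{id}-\Psi(0,\cdot)$ has degree $1$ on a large ball.

\begin{prop}\label{LS}
Let $X$ be a Banach space and $\Psi:[0,\Lambda]\times X\to X$ a continuous map
which takes bounded sets to relatively compact sets. Assume that the solutions of
$x=\tau\Psi(\lambda,x)$, for $\tau\in[0,1]$ and $\lambda\in[0,\Lambda]$, are
uniformly bounded. Then $\{(\lambda,x):x=\Psi(\lambda,x)\}$ has a connected
subset which meets both $\{0\}\times X$ and $\{\Lambda\}\times X$.
\end{prop}

\begin{lem}\label{continuum}
Fix a sufficiently small $\eps$. For every $\Lambda>0$ the map
$\Psi(\Lambda,\cdot)$ has a fixed point whose polynomial $P=P_0+I(R)$ is
admissible and satisfies $P\sim P_0$.
\end{lem}

\begin{proof}
For $\tau=1$ the right hand side of \eqref{pde} is a smooth function of $(z,P)$.
By elliptic regularity, the polynomial $P$ of any fixed point is smooth. It is
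admissible, because
\[
\supp\dbar P\subset\{z\in K:\ |\Delta(P(z))|\ge\eps\}.
\]
Let $P'$ come from a fixed point $(\lambda',Q')$ close to $(\lambda,Q)$. Then at
each $z\in K$ the discriminant varies by less than $\eps$ along the segment from
$P(z)$ to $P'(z)$. Hence $P\sim P'$ by \eqref{segment}. So the class of $P$ is a
locally constant function on the set of fixed points.

If $\lambda=0$, then $|P-P_0|\le c\,\eps^{1/(2n)}$ on $K$ by \eqref{Rbound}.
Since $\Delta(P_0)$ has no zero on $K$, \eqref{segment} gives $P\sim P_0$ for
small $\eps$. It remains to apply Proposition \ref{LS}, whose hypothesis is
\eqref{Rbound}.
\end{proof}

\subsection{Splitting off a line}

\begin{lem}\label{limit}
There are admissible polynomials $P_\lambda\sim P_0$, $\lambda\ge1$, which are
holomorphic for $|z|>c/\lambda$ and converge locally uniformly on $\cc$ to
$T_d+T_{d-1}$ as $\lambda\to\infty$.
\end{lem}

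\begin{proof}
Take $P$ from Lemma \ref{continuum} with $\Lambda=\lambda$, and write
\[
P=P_0+\lambda T_{d-1}+\sum_{k=1}^dr_k(z)w^{d-k}.
\]
By \eqref{growth} and \eqref{Rbound}, $|r_k(z)|\le c\lambda(1+|z|)^{k-1}$. Since
$R|_H=\lambda v$, Lemma \ref{interp} shows that $z^{1-k}r_k$ vanishes at
infinity. The Schwarz lemma, applied on a fixed disc around $\infty$, improves
the bound to
\[
|r_k(z)|\le c\lambda\,(1+|z|)^{k-2}.
\]
For $k=1$ more is true. The coefficient of $w^{d-1}$ in $F$ is bounded by
$d\sup|b|$, so $|\dbar r_1|\le c$ by \eqref{pde}. As $\dbar r_1$ is supported in
$K$ and $r_1(\infty)=0$, the Cauchy formula gives $|r_1|\le c$. Consequently
$\lambda^{-k}r_k(\lambda z)=O(1/\lambda)$ on compact sets, for every $k$.

Now put $P_\lambda(z,w):=\lambda^{-d}P(\lambda z,\lambda w)$. Under this
rescaling $P_0$ tends to $T_d$ by (ii), the term $\lambda T_{d-1}$ becomes
$T_{d-1}$, and the remaining terms tend to zero.
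\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use induction on $d$. For $d=1$ the discriminant is $1$ and \eqref{segment}
applies. Let $d\ge2$ and let $P_0$ be admissible. By Lemma \ref{sard} and
\eqref{segment} we may assume that $P_0$ is nonsingular. Write
\[
P_*:=T_d+T_{d-1}=(w-\zeta_*)\,T_{d-1},\qquad \zeta_*(z):=d\cdot z-1.
\]
On the disc $D:=\{|z|\le\frac1d\}$ we have
\begin{equation}\label{gap}
\re\bigl(jz-\zeta_*(z)\bigr)\ge\tfrac1d\qquad(j=1,\dots,d-1).
\end{equation}
So $\zeta_*$ is a simple root of $P_*$ over $D$, and $\Delta(P_*)$ has no zero
on the annulus $Y:=\{\frac1{2d}\le|z|\le\frac1d\}$.

By Lemma \ref{limit} there is $P\sim P_0$, with $\supp\dbar P\subset D\setminus
Y$, which is as close to $P_*$ on $D$ as we wish. By the implicit function
theorem, $P=(w-\zeta)S$ over $D$. Here $\zeta$ and $S$ are smooth, close to
$\zeta_*$ and $T_{d-1}$, and holomorphic wherever $P$ is. Take a smooth cut-off
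function $\beta$ equal to $1$ on $D\setminus Y$ and supported in the interior of
$D$. Define on all of $\cc$
\[
\zeta':=\zeta_*+\beta\,(\zeta-\zeta_*),\qquad
S':=T_{d-1}+\beta\,(S-T_{d-1}),\qquad P':=(w-\zeta')S'.
\]
These are holomorphic outside $Y\cup\supp\dbar P$. On $\supp\dbar P$ we have
$P'=P$, and on $Y$ both $P$ and $P'$ are close to $P_*$. Hence $P'$ and $S'$ are
admissible, and $P\sim P'$ by \eqref{segment}.

Let $\rho\ge0$. By \eqref{gap}, the root $\zeta'$ can be moved linearly to
$\zeta_*-\rho$ without meeting a root of $S'$ over $D$. Thus
$P'\sim(w-\zeta_*+\rho)S'$. By induction there is an admissible homotopy $S_t$
from $S'$ to $T_{d-1}$. Choose $\rho$ so large that $\zeta_*(z)-\rho$ is not a
root of $S_t(z)$ for any $(t,z)$ in the compact support of $\dbar S_t(z)$. Then
$(w-\zeta_*+\rho)S_t$ is an admissible homotopy. It ends at a holomorphic
polynomial, which is equivalent to $T_d$ by \eqref{segment}.
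\end{proof}

\section{Symplectic isotopy in $\cp^2$}

\subsection{Pencils and braided surfaces}
Embed $\cc^2$ in $\cp^2$ by $(z,w)\mapsto[z:w:1]$, and let $o:=[0:1:0]$. The
function $z$ extends to the linear projection
$\pr:\cp^2\setminus\{o\}\to\cp^1$. Let $\nu$ be the Fubini--Study form of area
$1$ on $\cp^1$.

\begin{defi}
A \emph{pencil} is a submersion $f:\cp^2\setminus\{o\}\to\cp^1$ which equals
$\pr$ near $o$ and satisfies $\omega\wedge f^*\nu>0$. Its fibres are oriented by
the orientations of $\cp^2$ and $\cp^1$, so that $\omega$ is positive on them. A
closed oriented surface $\Sigma\subset\cp^2\setminus\{o\}$ is
\emph{$f$-braided} if at each of its points either $f^*\nu$ is positive on
$T\Sigma$, or $T\Sigma=\ker df$ as oriented planes. A \emph{braided isotopy} is
a smooth family of pencils $f_t$, equal to $\pr$ on a common neighbourhood of
$o$, together with an isotopy of $f_t$-braided surfaces $\Sigma_t$.
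\end{defi}

By the description in Paragraph \ref{curve}, an admissible homotopy of
nonsingular polynomials $P_t$ gives a braided isotopy $(\pr,C(P_t))$. The next
lemma uses Thurston's construction of symplectic forms on fibrations \cite{Th}.

\begin{lem}\label{moser}
If the ends $\Sigma_0$ and $\Sigma_1$ of a braided isotopy are symplectic, then
they are symplectically isotopic.
\end{lem}

\begin{proof}
Use the coordinates $x=(z/w,1/w)$ centred at $o$. Take a ball $B$ around $o$
which misses all $\Sigma_t$ and on which $f_t=\pr$. There
$f_t^*\nu=\frac{i}{2\pi}\partial\dbar\log|x|^2$. Replace $\log|x|^2$ by a smooth
convex nondecreasing function of it, which is constant near $o$ and agrees with
$\log|x|^2$ near $\partial B$. This turns $f_t^*\nu$ into a smooth closed form
$\eta_t$ on $\cp^2$.

For $s\ge0$ the form $\omega+s\eta_t$ is K\"ahler on $B$. Outside $B$ its square
is $\omega^2+2s\,\omega\wedge f_t^*\nu>0$. So it is symplectic, and a positive
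multiple $\omega_{t,s}$ of it is cohomologous to $\omega$. Moser's argument in
the variable $s$, with $t$ as a parameter, gives a smooth family of
diffeomorphisms $\psi_{t,s}$ with $\psi_{t,0}=\mathrm{id}$ and
$\psi_{t,s}^*\omega_{t,s}=\omega$.

On $\Sigma_t$ we have $\eta_t\ge0$, and $\omega>0$ wherever $\eta_t$ vanishes.
By compactness there is $s_0$ such that $\omega_{t,s_0}$ is positive on
$\Sigma_t$ for all $t$. For $t=0$ and $t=1$, the form $\omega_{t,s}$ is positive
on $\Sigma_t$ for all $s\ge0$. Hence the surfaces $\psi_{t,s}^{-1}(\Sigma_t)$
form the required isotopy as $(t,s)$ runs along the path
$(0,0)\to(0,s_0)\to(1,s_0)\to(1,0)$.
\end{proof}

\subsection{From a symplectic surface to a polynomial}
We quote Gromov's theorem on lines \cite[2.4.A]{Gro}; see also \cite{McD},
\cite{Sk-2} and \cite{We}. Let $\widehat{\cp}{}^2$ be the blow-up of $\cp^2$ at
$o$. Its exceptional curve $E$ is identified with $\cp^1$ by $\pr$.

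\begin{prop}\label{gromov}
Let $J_t$ be a smooth path of $\omega$-tame almost complex structures on
$\cp^2$ which are standard on a neighbourhood of $o$. Then the proper transforms
of the $J_t$-holomorphic spheres of degree $1$ through $o$ are the fibres of a
smooth fibration $\hat f_t:\widehat{\cp}{}^2\to E$. It is the identity on $E$
and depends smoothly on $t$.
\end{prop}

\begin{lem}\label{braid}
Every closed connected symplectic surface $\Sigma\subset\cp^2\setminus\{o\}$ of
degree $d$ is joined by a braided isotopy to $(\pr,C(P))$, for some nonsingular
admissible polynomial $P$ of degree $d$.
\end{lem}

\begin{proof}
\emph{Step 1. Straightening the pencil.} Choose a tame structure $J_0$ for which
$\Sigma$ is holomorphic, and a path of tame structures $J_t$ ending at the
standard one, all standard near $o$. This is possible because the tame
structures on a symplectic vector space form a contractible set. Let $\hat f_t$
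be the fibrations of Proposition \ref{gromov}.

We make them linear near $o$. Let $\beta:\rr\to[0,1]$ be smooth, equal to $0$
near $0$ and to $1$ on $[1,\infty)$. In a blow-up chart $x=(y,y\xi)$,
$|\xi|\le2$, put
\[
f_t(y,\xi):=\hat f_t\bigl(\beta(|x|/r)\,y,\ \xi\bigr).
\]
The same formula is used with the two coordinates of $x$ interchanged, and
$f_t:=\hat f_t$ outside the ball $|x|\le r$. Since $\hat f_t(0,\xi)=\xi$, in this
ball the real partial differentials satisfy $D_\xi f_t=\mathrm{id}+O(r)$ and
$D_yf_t=O(1)$. So for small $r$ the map $f_t$ is a submersion, and
$|d\xi|=O(|dy|)$ on its fibres. As $dx=(dy,\ \xi\,dy+y\,d\xi)$, the tangent
planes of the fibres are within $O(r)$ of complex lines. Thus all fibres are
symplectic. The form $\omega\wedge f_t^*\nu$ therefore has no zeros, and it is
positive near $o$. So the $f_t$ are pencils, and $f_1=\pr$.

We take $r$ so small that the ball misses $\Sigma$. Two $J_0$-complex lines in a
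tangent space coincide or meet positively, so $\Sigma$ is $f_0$-braided. Choose
vector fields $Z_t$, vanishing near $o$, with $df_t(Z_t)=-\partial_tf_t$. Their
flow $\Phi_t$ satisfies $f_t\circ\Phi_t=f_0$. Hence $(f_t,\Phi_t(\Sigma))$ is a
braided isotopy, which ends at a $\pr$-braided surface $\Sigma'$. After a
unitary isotopy fixing $o$, we may assume that $\infty$ is a regular value of
$\pr|_{\Sigma'}$.

\smallskip
\emph{Step 2. The vertical tangencies.} Let $g:=f_0|_\Sigma$. For $q\in\Sigma$,
the structure $J_0$ descends through $df_0$ to a positively oriented complex
structure $j(q)$ on $T_{g(q)}\cp^1$, and $dg\circ J_0=j(q)\circ dg$. In charts
this is a linear Cauchy--Riemann equation for $g$. The map $g$ is not constant,
since no fibre contains a closed surface. By unique continuation
\cite[\S2.3]{McD-Sa}, $g-g(q)$ vanishes at $q$ to some finite order $m$. Its
lowest Taylor term solves the equation with the constant coefficient $j(q)$, so
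it is a complex monomial of degree $m$.

It follows that $\Sigma'$ has finitely many vertical tangencies. Translate one of
them to the origin of $\cc^2$. Near it, $\Sigma'$ is a graph
\[
z=h(w)=\ell_1\bigl((\ell_2w)^m\bigr)+O(|w|^{m+1}),\qquad
\ell_1,\ell_2\in GL^+(2,\rr),\quad m\ge2,
\]
oriented by $w$. Remove the remainder linearly, and then join $\ell_1$ and
$\ell_2$ to the identity. This gives a smooth family $h_s$ from $h_0=h$ to
$h_1=w^m$ such that, near $0$ and for some constant $c_1$,
\[
|h_s|+|\partial_sh_s|\le c_1|w|^m,\qquad |dh_s|\le c_1|w|^{m-1},\qquad
\det dh_s\ge c_1^{-1}|w|^{2m-2}.
\]
Let $\gamma:\cc\to[0,1]$ equal $1$ near $0$, with small support and with
$|w|\,|d\gamma|$ uniformly small. A slowly varying function of $\log|w|$ will
do. Then the maps $w\mapsto h_{s\gamma(w)}(w)$, $s\in[0,1]$, have positive
Jacobian for $w\ne0$. Their graphs give a braided isotopy, supported near the
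tangency, after which the surface is $z=w^m$ near the origin. We do this at each
tangency.

\smallskip
\emph{Step 3. The polynomial.} Now $\pr$ restricts to a branched covering of
degree $d$. Near each critical value $z_0$, use a cut-off function to deform
every unramified sheet $w_i(z)$ to the constant $w_i(z_0)$. The sheets stay
disjoint if the support is small. Then $P(z,w):=\prod_i(w-w_i(z))$, the product
over all $d$ sheets, is smooth, nonsingular, and holomorphic near the zeros of
its discriminant.

Over a small disc around $\infty$, the surface is described by the smooth map
$z\mapsto z^{-d}P(z,zw)$ into the connected manifold
$\calp_d\setminus\{\Delta=0\}$. A homotopy supported in this disc makes the map
equal to $T_d(1,w)$ near $\infty$. This is again a braided isotopy, and the
resulting polynomial is admissible.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $\Sigma$ be a closed connected symplectic surface of degree $d$. After a
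unitary isotopy it misses $o$. Lemma \ref{braid} joins it to $C(P)$, and Theorem
\ref{thm2} gives an admissible homotopy $P_t$ from $P$ to $T_d$. Choose a small
$a\in\cc$ as in Lemma \ref{sard}. Since $P$ is nonsingular and $a$ is small, the
polynomials $P+sa$, $s\in[0,1]$, are admissible and nonsingular. We obtain
braided isotopies
\[
\Sigma\ \rightsquigarrow\ C(P)\ \rightsquigarrow\ C(P+a)\ \rightsquigarrow\
C(T_d+a).
\]
The last surface is a smooth algebraic curve, hence symplectic. By Lemma
\ref{moser} it is symplectically isotopic to $\Sigma$. Almost every small $a$ is
allowed, so for two given surfaces of degree $d$ we can use the same $a$. Then
both are symplectically isotopic to the same curve. \qed

\begin{rem}
The positivity of the first Chern class of $\cp^2$ enters the deformation
argument only through the inequality \eqref{degree}, which holds in every
degree. Multiple components, which cause the bound $d\le6$ in \cite{Sh}, do not
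arise, because all our curves pass through $d$ distinct points of the line at
infinity. On the other hand, Lemma \ref{sard} smooths every singularity, so the
argument does not give the classification of nodal curves obtained in
\cite{L-L-S}.
\end{rem}

\end{document}
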